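\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bT}{\mathbf T}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\divG}{\operatorname{div}_\Gamma}
\newcommand{\gradG}{\nabla_\Gamma}
\newcommand{\DG}{D_\Gamma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
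\newcommand{\diam}{\operatorname{diam}}

\title{Global Weak Solutions for Fluid Deformable Surfaces\\ through Changes of Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a closed inextensible viscous surface that is driven by its Helfrich bending force and damped by friction. In this model the surface Stokes equations are posed on a surface that is itself unknown. We prove that a weak solution exists for all times, for every smooth immersed initial surface, whatever its genus and energy. Necks may close and the topology may change. The solution conserves area, dissipates energy, and satisfies the momentum balance with a square integrable surface pressure and without defect measures. At almost every time the surface consists of $H^3$ sheets away from a bounded number of points. The central step is an $L^2$ estimate for the pressure that remains valid when the surface degenerates. It follows that every classical solution can be continued beyond its maximal time of existence. We also show that the weak solution approaches an equilibrium along a sequence of times.
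\end{abstract}

\section{Introduction}
A lipid membrane flows in its tangent plane like a viscous incompressible fluid and resists bending like an elastic shell. Models for such \emph{fluid deformable surfaces} combine the surface stress of Scriven \cite{Scriven} with the energy of Helfrich \cite{Helfrich}; see \cite{AD,JOR}. Their inertia-free form is the surface Stokes--Helfrich system, which is the basis of many simulations, e.g., \cite{TMA,PV,ZSC,IPV}. Its viscous part is the surface vector-Laplacian. Gro{\ss}, Jankuhn, Olshanskii and Reusken \cite{GJOR} analyzed a trace finite element method for this operator on a fixed surface, as a first step towards computing flows on surfaces that move and may change their topology. This program raises a basic question. If the surface is an unknown, do the equations have a solution beyond the first singularity?

For a prescribed smooth evolution, the tangential flow problem is well-posed \cite{ORZ}. For an unknown surface, the results we are aware of are local in time or perturbative. Local well-posedness with inertia was proved by Wang, Zhang and Zhang \cite{WZZ} and by Abels, Liu and Poiatti \cite{ALP}. For a membrane in a Stokes fluid, local well-posedness and the stability of local minimizers are shown in \cite{KL,Lengeler}. The Willmore flow, which has neither viscosity nor pressure, is globally regular for spheres below an energy threshold \cite{KS04} and can fail to converge above it \cite{Blatt}; its weak solutions in \cite{PR} have small energy. For arbitrary energy, Brazda, Kru\v z\'ik and Stefanelli \cite{BKS} construct minimizing movements of the Helfrich functional in a Wasserstein metric. These are defined by a minimization scheme rather than by an equation, and they do not involve surface viscosity.

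In this paper we answer the question for the surface Stokes--Helfrich system with friction. The dissipation of this system is the bilinear form $a(\cdot,\cdot)$ of \cite{GJOR}, now acting on velocities with a free normal component. We prove that a global weak solution exists for every smooth immersed initial surface. No smallness, symmetry or topological assumption is made.

The main contributions are the following. We give a weak formulation that contains the transport equation, the constitutive law and the momentum balance as identities, and that remains meaningful when the topology changes. We prove an $L^2$ bound for the surface pressure on degenerating surfaces. This is the principal difficulty. The energy does not control the pressure, inf-sup constants deteriorate in a thin neck, and a large compressive pressure could wrinkle the surface and destroy compactness. From the pressure bound we derive strong convergence of the curvature away from finitely many points, and we show that these points leave no defect in the equations.

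Several ideas are taken from earlier work. Adding a higher order term to the energy and removing it away from concentration points goes back to Sacks and Uhlenbeck \cite{SU}; for curvature flows with such terms see \cite{Mantegazza}. The local curvature estimate follows the method of Kuwert and Sch\"atzle \cite{KS02}. The use of subsequences that depend on time is familiar from \cite{Ilmanen}, and Lemma~\ref{lem:ode} is close to the completeness argument in \cite{BMW}. The pressure estimate relies on the conformal charts of Sun and Zhou \cite{SZ}, which build on \cite{MS}, and on the bounded solutions of the divergence equation found by Bourgain and Brezis \cite{BB}.

Section~\ref{s:cont} contains the model, its weak formulation and the main theorem. In section~\ref{s:reg} we introduce a regularization with two parameters, one of which is removed in section~\ref{s:delta}. The estimates for the pressure and the curvature are derived in section~\ref{s:est}. They lead to a compactness theorem at a fixed time in section~\ref{s:comp}. The main theorem is proved in section~\ref{s:proof}.

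\section{Continuous problem}\label{s:cont}
Let $M$ be a closed, connected, oriented two-dimensional manifold. An \emph{$H^m$ surface} $\Gamma$, $m\ge3$, is a $C^1$ immersion $X:M\to\R^3$ that is locally the graph of an $H^m$ function. Self-intersections are allowed. We regard $\Gamma$ as $M$ with the induced metric, and write $\Gamma\cap B$ for $X^{-1}(B)$. Thus connectedness refers to $M$. Balls $B_r(x)$, distances and diameters refer to $\R^3$ unless they are called intrinsic. We use
\[
\bP=\mathbf I-\bn\bn^T,\qquad \bH=\DG\bn,\qquad \kappa=\tr\bH,\qquad
E_s(\bv)=\tfrac12\bP(\DG\bv+\DG\bv^T)\bP .
\]
Here $\bn$ is the unit normal, $\DG\bv=(\nabla\bv)\bP$ is the tangential derivative, and $\divG\bv=\tr\DG\bv$. The divergence of a matrix is taken row by row, and $\gradG$ is the covariant derivative. A norm without subscript is the $L^2$ norm on the surface.

Given a spontaneous curvature $c_0\in\R$ and a smooth function $\Phi\ge0$, the energy is
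\[
W(\Gamma)=\frac12\int_\Gamma(\kappa-c_0)^2\,ds+\Phi(\vol\Gamma),\qquad \vol\Gamma=\frac13\int_\Gamma x\cdot\bn\,ds .
\]
The term $\Phi$ models an osmotic pressure and may be zero. We look for $\Gamma(t)$, a velocity $\bu$ and a surface pressure $p$ such that
\begin{equation}\label{strong}
\bu-\divG\big(E_s(\bu)-p\bP\big)=b\,\bn,\qquad \divG\bu=0,\qquad \partial_tX=\bu,
\end{equation}
where $b=\Delta_\Gamma\kappa+(\kappa-c_0)|\bH|^2-\frac12\kappa(\kappa-c_0)^2-\Phi'(\vol\Gamma)$. The first term in \eqref{strong} is the friction. The friction coefficient, the viscosity and the bending rigidity have been normalized by the choice of units.

The force $b\bn$ is the negative gradient of $W$. In the direction $\bv$ the area element varies by $\divG\bv$, and $\kappa$ varies by $-\bn\cdot\Delta_\Gamma\bv-2\bH:\DG\bv$. For a smooth field $\bphi$ on $\R^3$ we therefore have
\begin{equation}\label{Wprime}
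\begin{split}
W'[\bphi]=\int_\Gamma&(\kappa-c_0)\big(\kappa\,\bn^T\nabla\bphi\,\bn-\bn\cdot(\bP:\nabla^2)\bphi-2\bH:\nabla\bphi\big)\\
&+\tfrac12(\kappa-c_0)^2\,\bP:\nabla\bphi+\Phi'(\vol\Gamma)\,\bphi\cdot\bn\;ds .
\end{split}
\end{equation}
This expression only requires $\bH\in L^2$.

To allow for changes of topology we represent $\Gamma$ by the measure $V_\Gamma$ on $\R^3\times S^2$ with $\int\psi\,dV_\Gamma=\int_\Gamma\psi(x,\bn)\,ds$, that is, by its oriented varifold.

\begin{definition}\label{def:surf}
A finite measure $V$ on $\R^3\times S^2$ with compact support is a \emph{generalized surface} with exceptional set $S\subset\R^3$ if the following hold. The set $S$ is finite and $V(S\times S^2)=0$. Every $x\notin S$ has a ball $B$ over which $V$ is a finite sum of measures $V_G$, where the \emph{sheets} $G$ are oriented $H^3$ graphs with boundary outside $B$. Finally, $\int|\bH|^2\,dV<\infty$.
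\end{definition}

The second derivatives of two $H^3$ functions agree almost everywhere on the set where the functions agree. Hence $\bH$ is a function of $(x,\bn)$ that is determined $V$-almost everywhere by $V$. So $W(V)$ and $W'[\bphi]$ are defined. Tangential derivatives of smooth functions of $(x,\bn)$ are given by the chain rule. They are affine in $\bH$, with smooth coefficients.

\begin{definition}\label{def:weak}
A \emph{weak solution} of \eqref{strong} with initial measure $V_0$ and initial energy $W_0$ consists of a weakly continuous family $(V_t)_{t\ge0}$, supported in a bounded set on bounded time intervals, and Borel functions $\bu,\bE$ of $(t,x,\bn)$ with the following properties. For all smooth $\psi(x)$, $\bw(x)$ and all $t$,
\begin{equation}\label{W1}
\int(\psi+\bw\cdot\bn)\,d(V_t-V_0)=\int_0^t\!\!\int\bu\cdot(\nabla\psi+\bn\operatorname{div}\bw)\,dV_\tau\,d\tau .
\end{equation}
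For almost every $t$, the measure $V=V_t$ is a generalized surface, the matrix $\bE$ is symmetric with $\bE\bn=0$ and $\tr\bE=0$, and there is $p\in L^2(V)$ such that
\begin{align}
&\int\bE:\bT+\bu\cdot\divG\bT\;dV=0,\label{W2}\\
&\int\bu\cdot\bv+(\bE-p\bP):\DG\bv\;dV+W'[\bphi]=0,\qquad \bv=\bphi+\bP\bpsi,\label{W3}\\
&W(V_t)+\int_0^t\!\!\int|\bu|^2+|\bE|^2\,dV_\tau\,d\tau\le W_0 .\label{W4}
\end{align}
Here $\bphi(x)$ and $\bpsi(x,\bn)$ are arbitrary smooth vector fields, and $\bT(x,\bn)$ is an arbitrary smooth symmetric matrix field with $\bT\bn=0$.
\end{definition}

\begin{remark}
For smooth embedded surfaces and smooth fields, \eqref{W1} states that the normal velocity is $\bu\cdot\bn$ and that $\divG\bu=0$. Equation \eqref{W2} states that $\bE=E_s(\bu)$, and \eqref{W3} is the first equation in \eqref{strong}. The test fields need not vanish on the exceptional set, so no external force or torque acts there. Since $\bT$ and $\bpsi$ depend on $\bn$, they separate sheets that cross or that touch with opposite orientation. Where several sheets coincide with equal orientation, $\bu$, $\bE$ and $p$ are averages over these sheets.
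\end{remark}

\begin{theorem}\label{thm:main}
Let $\Gamma_0$ be any smooth immersion of $M$. There is a weak solution of \eqref{strong} on $[0,\infty)$ with $V_0=V_{\Gamma_0}$ and $W_0=W(\Gamma_0)$. It has the following properties.
\begin{enumerate}
\item For every $t$, the measure $V_t$ has the mass of $V_0$. It is induced by a $W^{2,2}$ branched conformal immersion of a finite union of closed Riemann surfaces, whose genera add up to at most the genus of $M$.
\item For almost every $t$ the exceptional set of $V_t$ has at most $N$ points. The number $N$ depends only on $M$, $c_0$, $\Phi$, $W_0$ and the initial area.
\item There are times $t_j\to\infty$ such that suitable translates of $V_{t_j}$ converge weakly to a generalized surface which satisfies \eqref{W3} with $\bu=0$ and $\bE=0$.
\end{enumerate}
The same holds if $V_0\ne0$ is the weak limit of $V_{\Gamma_0^k}$, where the $\Gamma_0^k$ are smooth immersions of $M$ in a fixed ball with $W(\Gamma_0^k)\to W_0<\infty$.
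\end{theorem}

\begin{corollary}\label{cor:cont}
Every smooth solution of \eqref{strong} on an interval $[0,T_*)$, $T_*<\infty$, is the restriction of a weak solution on $[0,\infty)$.
\end{corollary}

\begin{remark}
The theorem permits singularities; it does not assert that they occur. We do not prove uniqueness, or integrability of $p$ in time. Sheets may pass through each other, and components that meet in an exceptional point may exchange a force there. Inertia, a surrounding bulk fluid and an exact volume constraint are not covered.
\end{remark}

\section{Regularized problem}\label{s:reg}
For $0<\eps\le1$ we set
\[
R(\Gamma)=\int_\Gamma\tfrac12|\gradG\kappa|^2+|\bH|^4\,ds,\qquad F_\eps=W+\eps R .
\]
Fix $K\ge1$ and call $\Gamma$ \emph{admissible} if $|\Gamma|\le K$ and $F_\eps(\Gamma)\le K$. We write $x\lesssim y$ if $x\le Cy$ with $C$ depending only on $K$, $M$, $c_0$ and $\Phi$. In particular $C$ does not depend on $\eps$.

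We recall some facts about smooth closed surfaces. The inequalities extend to $H^3$ surfaces by approximation. The Gauss--Bonnet theorem and Simon's monotonicity formula \cite[\S1]{Simon} give, for admissible $\Gamma$,
\begin{equation}\label{basic}
\int_\Gamma|\bH|^2\,ds\lesssim1,\qquad|\Gamma\cap B_r(x)|\lesssim r^2,\qquad\diam\Gamma\lesssim1,\qquad|\vol\Gamma|\lesssim1 .
\end{equation}
The Codazzi equation $\bP\divG\bH=\gradG\kappa$ and Simons' identity
\begin{equation}\label{simons}
\Delta_\Gamma\bH=\gradG^2\kappa+\kappa\bH^2-|\bH|^2\bH
\end{equation}
yield, after an integration by parts,
\begin{equation}\label{epsbound}
\eps\int_\Gamma|\gradG\bH|^2+|\bH|^4\,ds\lesssim\eps R(\Gamma)\lesssim1 .
\end{equation}
With an absolute constant $C_0$, the Michael--Simon inequality \cite{MiS} reads
\begin{equation}\label{MSineq}
\int_\Gamma f^2\,ds\le C_0\Big(\int_\Gamma|\gradG f|+|\kappa f|\,ds\Big)^2 .
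\end{equation}

The next lemma is due to Langer \cite{Langer}; see also \cite{Breuning}. Part (a) is proved there by applying Morrey's inequality on the graph, so only a local bound is needed.

\begin{lemma}\label{lem:langer}
{\rm(a)} Given $\rho,A>0$ there is $r>0$ with the following property. If $y\in\Gamma$ and $\int_{\Gamma\cap B_\rho(y)}|\bH|^4\le A$, then a neighborhood $G_y$ of $y$ is the graph of a function $f$ with $|\nabla f|\le1$ over the disc of radius $r$ in the tangent plane at $y$.

{\rm(b)} A sequence of immersions of $M$ in a fixed ball, with bounded area and bounded $\int|\bH|^4$, has a subsequence that converges in $C^1$ to an immersion, after composition with diffeomorphisms.
\end{lemma}

On such a graph, $|\nabla^2f|\lesssim|\bH|$ and $|\nabla^3f|\lesssim|\gradG\bH|+|\bH|^2$.

Let $\mathcal I$ be the open set of immersions in $H^3(M)^3$. For $X\in\mathcal I$ put $(\bu,\bv)_{3,X}=\sum_{j=0}^3\int_\Gamma\gradG^j\bu\cdot\gradG^j\bv\,ds$, where the derivatives act on Cartesian components. For $\delta>0$ we define $\bu=\bu(X)\in H^3(M)^3$ by
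\begin{equation}\label{reg}
\int_\Gamma\bu\cdot\bv+\big(E_s(\bu)+\eps^{-1}(\divG\bu)\bP\big):\DG\bv\,ds+\delta(\bu,\bv)_{3,X}=-F_\eps'[\bv]
\end{equation}
for all $\bv\in H^3(M)^3$. The corresponding dissipation is
\[
\cD(X)=\|\bu\|^2+\|E_s(\bu)\|^2+\eps^{-1}\|\divG\bu\|^2+\delta\|\bu\|_{3,X}^2 .
\]

\begin{lemma}\label{lem:ode}
For every $X(0)\in\mathcal I$ the equation $\partial_tX=\bu(X)$ has a solution in $C^1([0,\infty);\mathcal I)$. It satisfies
\begin{gather}
F_\eps(\Gamma(t))+\int_0^t\cD\,d\tau=F_\eps(\Gamma(0)),\label{energy}\\
\big|\,|\Gamma(t)|^{1/2}-|\Gamma(0)|^{1/2}\big|\le\tfrac12\big(\eps tF_\eps(\Gamma(0))\big)^{1/2}.\label{area}
\end{gather}
As long as $\Gamma(t)$ is admissible, we have for smooth $\psi(x,\bn)$
\begin{equation}\label{equi}
\Big|\frac d{dt}\int\psi\,dV_{\Gamma(t)}\Big|\lesssim\|\psi\|_{C^2}\,\cD^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The metric and the normal depend smoothly on $X$ as elements of $H^2$. So do $\bH$ and the Christoffel symbols as elements of $H^1$. Hence $F_\eps$ and the coercive bilinear form in \eqref{reg} are smooth on $\mathcal I$, and so is $X\mapsto\bu(X)$. This gives a local solution. Taking $\bv=\bu$ yields \eqref{energy}, and $\frac d{dt}|\Gamma|=\int\divG\bu$ yields \eqref{area}.

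Suppose the solution exists on $[0,T)$ with $T<\infty$. The area, $\int|\bH|^4$ and $\int|\gradG\bH|^2$ are bounded there. Sobolev's inequality on the graphs of Lemma~\ref{lem:langer}(a) gives
\[
\|\bu\|_{L^\infty}+\|\DG\bu\|_{L^\infty}+\|\gradG^2\bu\|_{L^4}\le C\|\bu\|_{3,X},
\]
with $C$ independent of $t$. The right-hand side is in $L^2(0,T)$ by \eqref{energy}. The metric changes at the rate $2E_s(\bu)$, so it stays uniformly equivalent to the initial one. In fixed coordinates on $M$ we then have
\begin{align*}
|\partial^2\bu|&\le C\big(|\gradG^2\bu|+|\partial^2X||\DG\bu|\big),\\
|\partial^3\bu|&\le C\big(|\gradG^3\bu|+|\partial^2X||\gradG^2\bu|+(|\partial^3X|+|\partial^2X|^2)|\DG\bu|\big).
\end{align*}
Gronwall's lemma bounds $X$ first in $W^{2,4}$ and then in $H^3$. Thus $\partial_tX\in L^1(0,T;H^3)$, and $X(t)$ has a limit in $\mathcal I$ as $t\uparrow T$. The solution is therefore global.

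Finally, $\partial_t\bn=-(\DG\bu)^T\bn$. Integration by parts gives
\[
\frac d{dt}\int_\Gamma\psi\,ds=\int_\Gamma\bu\cdot\nabla_x\psi+\psi\divG\bu+\bu\cdot\divG\big(\bn\,(\bP\nabla_{\bn}\psi)^T\big)\,ds .
\]
The last divergence is bounded by $C\|\psi\|_{C^2}(1+|\bH|)$, and \eqref{equi} follows from \eqref{basic}.
\end{proof}

\section{Removal of the Sobolev term}\label{s:delta}
In this section $\eps$ is fixed. We show that for small $\delta$ a surface with bounded dissipation is close to an exact solution of a stationary problem.

\begin{definition}
An \emph{$\eps$-state} consists of an admissible $H^5$ surface $\Gamma$, a vector field $\bu\in L^2(\Gamma)$ and a symmetric matrix field $\bE\in L^2(\Gamma)$ with $\bE\bn=0$. They satisfy \eqref{W2}, read as an integral over $\Gamma$, and, with $p=-\eps^{-1}\tr\bE$,
\begin{equation}\label{state}
\int_\Gamma\bu\cdot\bv+(\bE-p\bP):\DG\bv\,ds+F_\eps'[\bv]=0\qquad\text{for all }\bv\in H^3(\Gamma)^3 .
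\end{equation}
Its \emph{size} is $a=(\|\bu\|^2+\|\bE\|^2+\eps^{-1}\|\tr\bE\|^2)^{1/2}$.
\end{definition}

We write $\bu V$ and $\bE V$ for the images of $\bu\,ds$ and $\bE\,ds$ under $(X,\bn)$. The triple $(V_\Gamma,\bu V,\bE V)$ is called \emph{the measures} of the state. The measures of $X\in\mathcal I$ are formed in the same way with $\bu(X)$ and $E_s(\bu(X))$.

\begin{lemma}\label{lem:delta}
Let $\delta_k\to0$. Let $X_k\in\mathcal I$ be admissible and contained in a fixed ball, and let $\cD(X_k)$, computed with $\delta=\delta_k$, be bounded. Then there are a subsequence and an $\eps$-state such that the reparametrized surfaces converge to its surface in $C^1$, the measures converge weakly to its measures, $F_\eps$ converges, and $a^2\le\liminf\cD(X_k)$.
\end{lemma}

\begin{proof}
By \eqref{epsbound} and Lemma~\ref{lem:langer}(b) we may assume $C^1$ convergence. Near each point the surfaces are then graphs of functions $f_k$ over a fixed disc $D$. These converge to some $f$ weakly in $H^3$, and hence strongly in $W^{2,q}$ for all $q<\infty$. We may also assume that $\bu_k$ and $E_s(\bu_k)$ converge weakly in $L^2$ to limits $\bu$ and $\bE$. The bound for $a$ follows. Identity \eqref{W2} holds for each $k$ and passes to the limit, because $\bH_k$ converges strongly in $L^2$.

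On a graph, $\kappa=-J^{-1}g^{ij}f_{ij}$, where $g$ is the metric and $J=(1+|\nabla f|^2)^{1/2}$. For $\zeta$ with compact support in $D$ we obtain
\begin{equation}\label{graphvar}
F_\eps'[\zeta\mathbf e_3]=\int_D\eps A(\nabla f)[\nabla^3f,\nabla^3\zeta]+\sum_{j=0}^3Q_j\cdot\nabla^j\zeta\,dx .
\end{equation}
Here $A(\nabla f)[\nabla^3f,\nabla^3\zeta]=J^{-1}g^{kl}g^{ij}g^{mn}f_{ijk}\zeta_{mnl}$ is a uniformly elliptic form of order six, and $Q_0$ is a constant. The other $Q_j$ are polynomials in $\nabla^2f$ and $\nabla^3f$ whose coefficients are smooth functions of $\nabla f$. The polynomial $Q_3$ is quadratic in $\nabla^2f$ and does not contain $\nabla^3f$, and
\[
|Q_2|\lesssim1+|\nabla^3f||\nabla^2f|+|\nabla^2f|^3,\qquad|Q_1|\lesssim1+|\nabla^3f|^2+|\nabla^2f|^4 .
\]

Let $w_k=f_k-f$ and $\eta\in C_c^\infty(D)$. Test \eqref{reg} with $\bv=\eta^2w_k\mathbf e_3$. This field is bounded in $H^3$ and tends to zero in $W^{2,q}$ for all $q<\infty$. The term with $\delta_k$ is $O(\delta_k^{1/2})$, and the other terms on the left of \eqref{reg} tend to zero. In \eqref{graphvar}, $Q_3$ converges strongly in $L^2$, $Q_2$ is bounded in $L^{3/2}$, and $Q_1$ is bounded in $L^1$. Thus all terms with $Q_j$ tend to zero, and so does the principal term. Since $A(\nabla f_k)\to A(\nabla f)$ uniformly, this gives
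\[
\int_DA(\nabla f)[\nabla^3(\eta w_k),\nabla^3(\eta w_k)]\,dx\to0 .
\]
By G{\aa}rding's inequality, $f_k\to f$ in $H^3_{\rm loc}$. Hence $F_\eps$ converges, and we can pass to the limit in \eqref{reg} for every fixed $\bv\in C_c^\infty(D)^3$. A partition of unity and density give \eqref{state}.

It remains to show $f\in H^5_{\rm loc}$. By \eqref{state} and \eqref{graphvar}, $f$ solves a scalar elliptic equation of order six in divergence form, with H\"older continuous coefficients $A(\nabla f)$. Its right-hand side consists of the terms with $Q_j$ and of a viscous term in $H^{-1}$. We use the interior $L^q$ theory for such equations \cite[Ch.~6]{Morrey} three times, always for all $q<\infty$. Initially $Q_3\in L^q$, $Q_2\in L^s$ for all $s<2$, and $Q_1\in L^1$. In two dimensions this places the right-hand side in $W^{-3,q}$, so $f\in W^{3,q}_{\rm loc}$. Now the coefficients are Lipschitz, $Q_3\in W^{1,q}$ and $Q_1,Q_2\in L^q$. The right-hand side is in $W^{-2,q}$, so $f\in W^{4,q}_{\rm loc}$. Then the coefficients are $C^2$, $Q_3\in W^{2,q}$ and $Q_2\in W^{1,q}$. The right-hand side is in $H^{-1}$, so $f\in H^5_{\rm loc}$.
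\end{proof}

\section{Uniform estimates}\label{s:est}
We now derive estimates for $\eps$-states that do not depend on $\eps$. The usual variation formulas hold on $H^5$ surfaces, by approximation. In particular $F_\eps'[\bv]=0$ for tangential $\bv$. By density,
\begin{equation}\label{tang}
\int_\Gamma p\divG\bv\,ds=\int_\Gamma\bu\cdot\bv+\bE:\DG\bv\,ds\qquad\text{for all tangential }\bv\in H^1(\Gamma)^3 .
\end{equation}
For a smooth field $\bphi$ on $\R^3$, differentiating the density of $R$ along $x+\tau\bphi(x)$ gives
\begin{equation}\label{Rprime}
|R'[\bphi]|\lesssim\|\nabla\bphi\|_{C^2}\int_{\Gamma\cap\operatorname{supp}\nabla\bphi}1+|\gradG\bH|^2+|\bH|^4\,ds .
\end{equation}
Indeed, $\kappa$ and $\bH$ vary by $O(1+|\bH|)$, and $\gradG\kappa$ varies by $O(1+|\bH|^2+|\gradG\bH|)$. Together with \eqref{Wprime} and \eqref{epsbound} this shows
\begin{equation}\label{Fprime}
|F_\eps'[\bphi]|\lesssim\|\bphi\|_{C^3}.
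\end{equation}
The same bound holds for a field that equals $\bphi$ on an open subset $U$ of $\Gamma$ and zero elsewhere, provided $\bphi$ vanishes near $\partial U$.

\subsection{The pressure}
Let $e_0>0$ be small enough for Lemmas~\ref{lem:chart} and~\ref{lem:curv} below. For $0<s\le1$, a point $y\in\Gamma$ is called \emph{$s$-regular} if $\int_{\Gamma\cap B_s(y)}|\bH|^2\le e_0$. We write $D_s$ for the planar disc of radius $s$.

\begin{lemma}\label{lem:chart}
There is $c\in(0,1)$, depending only on $K,M,c_0,\Phi$, such that every $s$-regular point $y$ of an admissible $H^5$ surface has a chart $Y:D_s\to\Gamma$ with
\[
Y(0)=y,\qquad c|\xi|\le|\nabla Y\xi|\le|\xi|\quad(\xi\in\R^2),\qquad\|\nabla^2Y\|_{L^2(D_s)}\le c^{-1}.
\]
\end{lemma}

\begin{proof}
We use \cite[Proposition~1.3 and Lemma~4.2]{SZ}. For every $A$ there are $e,\alpha,C>0$ with the following property. Let a smooth surface be properly immersed in the unit ball, with area at most $A$ and $\int|\bH|^2\le e$. Then each point over $B_{1/2}(0)$ is the center of a conformal chart on $D_1$ that contains the intrinsic ball of radius $\alpha$. Its conformal factor $e^{2\lambda}$ satisfies $\|\lambda\|_{L^\infty(D_{1/2})}+\|\nabla\lambda\|_{L^2(D_{1/2})}\le C$.

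By \eqref{basic} we can apply this, after scaling, to a smooth immersion that is $C^2$ close to $\Gamma$. A conformal chart satisfies $|\nabla^2Y|\lesssim e^\lambda|\nabla\lambda|+e^{2\lambda}|\bH|$. The claim follows by restricting and dilating the chart.
\end{proof}

The image $O_y=Y(D_s)$ is connected, lies in $B_s(y)$, has area comparable to $s^2$, and contains the intrinsic ball of radius $cs$ around $y$.

\begin{lemma}\label{lem:osc}
Consider an $\eps$-state and a connected set $U\subset\Gamma$ of $s$-regular points with $\diam U\le\Lambda s$. Let $U^s$ be the part of $\Gamma$ within distance $s$ of $U$. There is a number $p_U$ with
\[
\|p-p_U\|_{L^2(U)}\le C(\Lambda)\big(\|\bu\|_{L^2(U^s)}+\|\bE\|_{L^2(U^s)}\big).
\]
\end{lemma}

\begin{proof}
First consider one chart $O=Y(D_s)$, with area element $J$. Let $p_O$ be the mean of $p$ over $O$, and $q=p-p_O$. The function $J\,q\circ Y$ has mean zero on $D_s$. By \cite[\S7]{BB} there is $\bw\in H_0^1(D_s)^2\cap L^\infty$ with
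\[
\operatorname{div}\bw=J\,q\circ Y,\qquad\|\bw\|_{L^\infty}+s^{-1}\|\bw\|_{L^2}+\|\nabla\bw\|_{L^2}\lesssim\|q\|_{L^2(O)} .
\]
This estimate is invariant under scaling. The Piola transform $\bv=(J^{-1}\nabla Y\bw)\circ Y^{-1}$, extended by zero, is tangential and satisfies $\divG\bv=q$ on $O$. Moreover,
\[
\|\bv\|+\|\DG\bv\|\lesssim\|\bw\|_{H^1}+\|\nabla^2Y\|_{L^2}\|\bw\|_{L^\infty}\lesssim\|q\|_{L^2(O)} .
\]
The $L^\infty$ bound for $\bw$ is needed here, since $\nabla^2Y$ is only in $L^2$. From \eqref{tang} we get
\begin{equation}\label{local}
\|p-p_O\|_{L^2(O)}\lesssim\|\bu\|_{L^2(O)}+\|\bE\|_{L^2(O)} .
\end{equation}

Next choose a maximal family $y_1,\dots,y_m\in U$ with mutual intrinsic distances at least $cs/2$. The intrinsic balls of radius $cs/4$ around these points are disjoint and have area $\gtrsim s^2$. So $m\le C(\Lambda)$ by \eqref{basic}. The balls of radius $cs/2$ cover the connected set $U$. Any two of them are therefore joined by a chain in which consecutive balls intersect. If the balls around $y_i$ and $y_j$ share a point $z$, then $O_{y_i}\cap O_{y_j}$ contains the intrinsic ball of radius $cs/2$ around $z$, whose area is $\gtrsim s^2$. By \eqref{local}, the means of $p$ over these two charts differ by at most $Cs^{-1}(\|\bu\|_{L^2(U^s)}+\|\bE\|_{L^2(U^s)})$. The claim follows with $p_U=p_{O_{y_1}}$.
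\end{proof}

The tangential equation does not determine the constants $p_U$. We control them by testing with dilations. Fix an integer $N\lesssim1$ such that $\int_\Gamma|\bH|^2\le Ne_0$ for all admissible $\Gamma$. Let $S\subset\R^3$ be a nonempty set of at most $N$ points, and put $d=\operatorname{dist}(\cdot,S)$. For $0<\rho\le1$ we say that a sequence $(\Gamma_k)$ satisfies the \emph{$(\rho,e)$-condition} if for every $r>0$ and all sufficiently large $k$,
\[
\int_{\Gamma_k\cap B_\rho(x)\cap\{d\ge r\}}|\bH|^2\,ds\le e\qquad\text{for all }x\in\R^3 .
\]
If $e\le e_0$ and $r>0$, then for large $k$ every $y\in\Gamma_k$ with $d(y)\ge r$ is $\min(\rho,d(y)/2)$-regular.

\begin{lemma}\label{lem:pressure}
Consider a sequence of $\eps_k$-states whose sizes satisfy $\limsup a_k\le a$.

{\rm(i)} Under the $(\rho,e_0)$-condition, $\limsup\|p_k\|_{L^2(\Gamma_k\cap\{d\ge r\})}\le C(r)(1+a)$ for $0<r\le\rho$.

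{\rm(ii)} There is $e_1\in(0,e_0]$ such that under the $(\rho,e_1)$-condition this bound holds with a constant $C(\rho)$ that is independent of $r$.

\noindent The constants do not depend on $S$ or on the sequence.
\end{lemma}

\begin{proof}
Throughout, $k$ is large and we omit it. Let $6r'\le r\le\rho$. Let $U$ be a component of $\Gamma\cap\{d>r'\}$ that contains a point $y$ with $d(y)\ge r$. Take a smooth $\chi_0:[0,\infty)\to[0,1]$ that vanishes on $[0,2]$ and equals one on $[3,\infty)$, and put $\chi(x)=\prod_{z\in S}\chi_0(|x-z|/r')$. Define
\[
\bv=\chi(x)(x-y)\ \text{ on }U,\qquad\bv=0\ \text{ on }\Gamma\setminus U .
\]
On $U$ we have $\divG\bv=2\chi+\gradG\chi\cdot(x-y)$. The chart $O_y$ with $s=r/2$ lies in $U$, and $\chi=1$ on it. The gradient of $\chi$ is $\lesssim1/r'$ and is supported on a part of $\Gamma$ of area $\lesssim r'^2$. Hence, with constants $c_1,C_1>0$ depending only on $K,M,c_0,\Phi$,
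\begin{equation}\label{dil}
\int_\Gamma\divG\bv\,ds\ge c_1r^2-C_1r'\diam U .
\end{equation}

(i) Choose $r'$ as a small fixed multiple of $r^2$. Then the right-hand side of \eqref{dil} is at least $c_1r^2/2$. Lemma~\ref{lem:osc} with $s=r'/2$ gives $\|p-p_U\|_{L^2(U)}\le C(r)a_k$. By \eqref{state} and \eqref{Fprime},
\[
p_U\int_\Gamma\divG\bv\,ds=\int_\Gamma\bu\cdot\bv+\bE:\DG\bv-(p-p_U)\divG\bv\,ds+F_\eps'[\bv],
\]
and the right-hand side is bounded by $C(r)(1+a_k)$. This bounds $p_U$. Each such component has area $\gtrsim r^2$, so there are at most $C(r)$ of them. This proves (i).

(ii) Let $\theta\in(0,1/6]$ be fixed below, and let $r\le r_0:=\rho/(8N)$. Denote by $\mathcal U(r)$ the set of components of $\Gamma\cap\{\theta r<d<4r\}$ that meet $\{r\le d\le2r\}$. Each has diameter at most $8Nr$ and area $\gtrsim r^2$. By \eqref{basic} their number is $\lesssim1$.

We claim that every $U\in\mathcal U(r)$ contains a point with $d=2r$. Otherwise $d<2r$ on $U$. Then $U$ is a component of $\Gamma\cap\{d>\theta r\}$, and $\diam U\le4Nr<\rho$. We apply \eqref{dil} with $r'=\theta r$, the divergence theorem and the $(\rho,e_1)$-condition:
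\[
(c_1-4NC_1\theta)r^2\le\int_\Gamma\divG\bv\,ds=\int_U\kappa\,\bn\cdot\bv\,ds\le\|\kappa\|_{L^2(U)}|U|^{1/2}\diam U\lesssim e_1^{1/2}r^2 .
\]
For $\theta$ and $e_1$ small this is a contradiction, and the claim follows. We fix such $\theta$ and $e_1$.

Let $g(r)$ be the $L^2$ norm of $(\bu,\bE)$ over $\Gamma\cap\{\theta r/2\le d\le5r\}$. Lemma~\ref{lem:osc} with $s=\theta r/2$ gives
\begin{equation}\label{shell}
\|p-p_U\|_{L^2(U)}\lesssim g(r)\qquad\text{for }U\in\mathcal U(r).
\end{equation}
Suppose $2r\le r_0$ and take $y\in U$ with $d(y)=2r$. This point belongs to some $U'\in\mathcal U(2r)$. The chart $O_y$ with $s=r$ lies in $U\cap U'$ and has area $\gtrsim r^2$. Therefore $r|p_U-p_{U'}|\lesssim g(r)+g(2r)$.

Put $r_j=2^{-j}r_0$ and $g_j=g(r_j)$. Let $m_j$ be the maximum of $r_j|p_U|$ over $U\in\mathcal U(r_j)$, or zero if this set is empty. We have shown
\[
m_j\le\tfrac12m_{j-1}+C(g_j+g_{j-1}).
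\]
For any fixed $J$ this holds for all $1\le j\le J$ once $k$ is large. The sets in the definition of the $g_j$ have bounded overlap, so $\sum g_j^2\lesssim a_k^2$. Together with \eqref{shell} we obtain
\[
\|p\|^2_{L^2(\Gamma\cap\{r_J\le d\le2r_0\})}\lesssim\sum_{j=0}^J(m_j^2+g_j^2)\lesssim m_0^2+a_k^2 ,
\]
with a constant independent of $J$. Part (i) with $r=\theta r_0$ bounds $p$ on $\{d\ge\theta r_0\}$, and by \eqref{shell} it also bounds $m_0$. This completes the proof.
\end{proof}

\subsection{The curvature}
\begin{lemma}\label{lem:curv}
Consider an $\eps$-state and $\gamma\in C_c^\infty(\R^3;[0,1])$ with $\int_{\Gamma\cap\{\gamma>0\}}|\bH|^2\le e_0$. Then
\[
\int_\Gamma\gamma^4\big(|\gradG\bH|^2+|\bH|^4\big)\,ds\le C\big(1+a^2+\|p\|^2_{L^2(\Gamma\cap\{\gamma>0\})}\big),
\]
where $C$ depends on $\|\gamma\|_{C^2}$ but not on $\eps$.
\end{lemma}

\begin{proof}
In this proof $C_0$ denotes absolute constants, while $C$ may also depend on $K,M,c_0,\Phi$ and $\|\gamma\|_{C^2}$. We have $|\gradG\gamma|\le C$ and $|\gradG^2\gamma|\le C(1+|\bH|)$. Put
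\[
I_1=\int\gamma^4|\gradG\bH|^2,\quad J_1=\int\gamma^4|\bH|^4,\quad I_2=\int\gamma^4|\bH|^2|\gradG\bH|^2,\quad J_2=\int\gamma^4|\bH|^6 .
\]
We apply \eqref{MSineq} to $\gamma^2|\bH|^2$ and to $\gamma^2|\bH|^3$, and split off one factor $|\bH|$ by the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{absorb}
J_1\le C_0e_0(I_1+J_1)+C,\qquad J_2\le C_0e_0(I_2+J_2)+CR .
\end{equation}

We test \eqref{state} with $\varphi\bn$, where $\varphi=\gamma^4\kappa\in H^3(\Gamma)$. Then
\begin{equation}\label{normal}
W'[\varphi\bn]+\eps R'[\varphi\bn]=-\int_\Gamma\big(\bu\cdot\bn+(\bE-p\bP):\bH\big)\varphi\,ds\le J_1+C\big(1+a^2+\|p\|^2_{L^2(\gamma>0)}\big).
\end{equation}
By \eqref{simons} and the Codazzi equation, $I_1\le2\int\gamma^4|\gradG\kappa|^2+C_0J_1+C$. Hence
\begin{equation}\label{Wlow}
W'[\varphi\bn]\ge\int_\Gamma\gradG\kappa\cdot\gradG\varphi\,ds-C_0J_1-C\ge\tfrac14I_1-C_0J_1-C .
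\end{equation}

Under a normal variation $\varphi\bn$, the shape operator varies by $-\gradG^2\varphi-\varphi\bH^2$ and the inverse metric by $-2\varphi\bH$. Thus
\begin{align*}
R'[\varphi\bn]=\int_\Gamma&\Delta_\Gamma\kappa\,(\Delta_\Gamma\varphi+|\bH|^2\varphi)+\big(\tfrac12\kappa|\gradG\kappa|^2-\bH\gradG\kappa\cdot\gradG\kappa\big)\varphi\\
&-4|\bH|^2\bH:\gradG^2\varphi+\big(\kappa|\bH|^4-4|\bH|^2\tr\bH^3\big)\varphi\;ds .
\end{align*}
We estimate the four terms in turn. The first contains $\int\gamma^4|\Delta_\Gamma\kappa|^2$, which absorbs the mixed products by Young's inequality. So this term is at least $-C_0J_2-C(1+R)$. The second is at least $-2\sqrt2\,I_2$, because $|\kappa|\le\sqrt2|\bH|$ and $|\gradG\kappa|\le\sqrt2|\gradG\bH|$. The fourth is at least $-C_0J_2$. In the third we replace $\gradG^2\kappa$ by means of \eqref{simons} and integrate by parts. This gives the lower bound
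\[
4\int\gamma^4\gradG(|\bH|^2\bH)\cdot\gradG\bH-C_0J_2-C\int\gamma^3|\bH|^3|\gradG\bH|+\gamma^2|\bH|^4+\gamma^3|\bH|^5 .
\]
The first integral is at least $I_2$. The last term is bounded in modulus by $\frac1{10}I_2+J_2+CR$. Since $4-2\sqrt2-\frac1{10}>1$, we arrive at
\[
R'[\varphi\bn]\ge I_2-C_0J_2-C(1+R).
\]
For small $e_0$, the second inequality in \eqref{absorb} now yields $\eps R'[\varphi\bn]\ge-C\eps(1+R)\ge-C$. We insert this and \eqref{Wlow} into \eqref{normal}, and absorb $J_1$ by the first inequality in \eqref{absorb}.
\end{proof}

\section{Compactness at a fixed time}\label{s:comp}
\begin{theorem}\label{thm:slice}
Let $\eps_k\to0$. Consider $\eps_k$-states in a fixed ball whose sizes satisfy $\limsup a_k\le a<\infty$ and whose measures converge weakly. Then the limit has the form $(V,\bu V,\bE V)$, where $V$ is a generalized surface with at most $N$ exceptional points, and
\[
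W(V)\le\limsup F_{\eps_k}(\Gamma_k),\qquad\int|\bu|^2+|\bE|^2\,dV\le a^2 .
\]
The matrix $\bE$ is symmetric with $\bE\bn=0$ and $\tr\bE=0$. Equations \eqref{W2} and \eqref{W3} hold with a pressure that satisfies
\begin{equation}\label{pbound}
\|p\|_{L^2(V)}\le C_V(1+a).
\end{equation}
The constant $C_V$ depends only on $V$, $K$, $M$, $c_0$ and $\Phi$, and not on the sequence.
\end{theorem}

\begin{proof}
We pass to subsequences without mention. The representation of the limit by densities, and the bound for $\bu$ and $\bE$, follow from the Cauchy--Schwarz inequality; cf.~\cite{Hutchinson}. The algebraic properties of $\bE$ follow from those of $\bE_k$ and from $\|\tr\bE_k\|\le\eps_k^{1/2}a_k$. By \eqref{basic},
\begin{equation}\label{dens}
V(B_r(x)\times S^2)\lesssim r^2 .
\end{equation}

\emph{Step 1: local bounds.} Let $\nu$ be the weak limit on $\R^3$ of the measures $|\bH_k|^2\,ds$. Let $S$ be the set of its atoms of mass at least $e_0$; if there are none, let $S$ be an arbitrary point. Then $S$ has at most $N$ points. We note that
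\begin{equation}\label{crit}
\nu\big(\overline{B_\rho(x)}\setminus S\big)<e\ \text{ for all }x\quad\Longrightarrow\quad\text{the $(\rho,e)$-condition holds.}
\end{equation}
Indeed, if the condition failed along centers $x_k\to x$, the compact set $\overline{B_\rho(x)}\cap\{d\ge r\}$ would have $\nu$-measure at least $e$. All atoms outside $S$ have mass less than $e_0$. By compactness, the hypothesis in \eqref{crit} holds with $e=e_0$ for some $\rho$. Lemma~\ref{lem:pressure}(i) and Lemma~\ref{lem:curv} now give
\begin{equation}\label{locbound}
\limsup_{k\to\infty}\int_{\Gamma_k\cap\{d\ge r\}}p_k^2+|\gradG\bH_k|^2+|\bH_k|^4\,ds<\infty\qquad\text{for every }r>0 .
\end{equation}

\emph{Step 2: convergence of the sheets.} Let $x\notin S$. By \eqref{locbound}, Lemma~\ref{lem:langer}(a) applies with one radius $r$ at all points of $\Gamma_k$ in $B=B_{r/8}(x)$, if $r$ is small. Let $y,y'\in\Gamma_k\cap B$. If $y'\in G_y$, their intrinsic distance is less than $r/2$. Conversely, if their intrinsic distance is less than $r$, then $y'\in G_y$. So $y'\in G_y$ is an equivalence relation, and $\Gamma_k\cap B$ is a disjoint union of sets $G_y\cap B$. The intrinsic balls of radius $r/2$ around the representatives are disjoint, so their number is bounded.

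We may assume that this number is constant and that the base points and the oriented planes converge. By \eqref{locbound} the graph functions converge weakly in $H^3$, hence strongly in $C^1$ and in $H^2$. On each sheet $\bu_k$, $\bE_k$ and $p_k$ converge weakly in $L^2$. Averaging these limits over the sheets through $(x,\bn)$ gives $\bu$, $\bE$ and a function $p$. A diagonal argument defines $p$ everywhere outside $S$.

Thus $V$ is a generalized surface with exceptional set $S$, and the bound for $W(V)$ holds. Outside $S$, the measure $\nu$ is the projection of $|\bH|^2V$ to $\R^3$.

\emph{Step 3: the pressure.} By \eqref{dens}, the projection of $|\bH|^2V$ has no atoms. So there is $\rho\in(0,1]$, chosen in dependence on $V$ alone, such that it gives mass less than $e_1$ to every closed ball of radius $\rho$. By Step~2 and \eqref{crit}, the $(\rho,e_1)$-condition holds. Lemma~\ref{lem:pressure}(ii) and weak lower semicontinuity yield \eqref{pbound}.

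\emph{Step 4: the equations.} Suppose first that $\bT$ and $\bpsi$ vanish near $S$, and that $\bphi$ is constant near each point of $S$. We use \eqref{state} with $\bv=\bphi+\bP\bpsi$, and recall that $F'_{\eps_k}[\bP\bpsi]=0$. By \eqref{Rprime} and \eqref{locbound}, $\eps_kR'[\bphi]\to0$. The friction term and the volume term converge because the measures do. All other terms are supported away from $S$. Each of them is either at most quadratic in $\bH_k$, or affine in $\bH_k$ times one of $\bu_k,\bE_k,p_k$. They converge by Step~2, and \eqref{W2} and \eqref{W3} follow.

For general test fields let $\chi_z(x)=1-\chi_0(|x-z|/r)$, $z\in S$, with $r$ small. We subtract
\[
\sum_{z\in S}\chi_z\bT,\qquad\sum_{z\in S}\chi_z\bpsi,\qquad\sum_{z\in S}\chi_z\big(\bphi-\bphi(z)\big)
\]
from $\bT$, $\bpsi$ and $\bphi$. The remaining fields are of the type just treated. The subtracted fields are supported over $Z_r=\{d\le3r\}$. The first two have tangential derivatives of size $O(r^{-1}+|\bH|)$. The third has a bounded gradient and second derivatives of size $O(r^{-1})$. By \eqref{Wprime} and \eqref{dens}, their contribution to \eqref{W2} and \eqref{W3} is at most
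\[
C\,\big\|\,|\bu|+|\bE|+|p|+|\bH|+1\,\big\|_{L^2(Z_r\times S^2,\,V)} .
\]
This tends to zero as $r\to0$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}
We treat the general initial data $\Gamma_0^k$; a single surface corresponds to a constant sequence.

\emph{Step 1: choice of the parameters.} Take $\eps_k\to0$ with $\eps_kR(\Gamma_0^k)\to0$. Let $\Gamma_k(t)$ be the flow from Lemma~\ref{lem:ode} that starts at $\Gamma_0^k$, with parameters $\eps_k$ and $\delta_k$. Denote its dissipation by $\cD_k(t)$. By \eqref{energy} and \eqref{area}, there is $K$ such that $\Gamma_k(t)$ is admissible for $t\le1/\eps_k$ and large $k$, whatever $\delta_k$ is. This $K$ depends only on $W_0$ and the mass of $V_0$. On bounded time intervals the areas converge to that mass. The barycenter moves with speed at most $C\cD_k^{1/2}$. Hence the surfaces stay in a bounded set on bounded time intervals.

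Fix a sequence $(\xi_i)$ that is dense in the unit ball of $C_0(\R^3\times S^2)$. We identify a measure $\mu$ with $(2^{-i}\int\xi_i\,d\mu)_i\in\ell^2$, componentwise for vector measures. For bounded measures with support in a fixed ball, weak convergence is convergence in $\ell^2$.

By Lemma~\ref{lem:delta} and an argument by contradiction, we can choose $\delta_k$ so small that the following holds. For every admissible $X\in\mathcal I$ in $B_k(0)$ with $\cD(X)\le k$ there is an $\eps_k$-state of size at most $\cD(X)^{1/2}+1/k$ whose surface, energy $F_{\eps_k}$ and measures are within $1/k$ of those of $X$. Surfaces are compared in the Hausdorff distance and measures in $\ell^2$. Consequently, for fixed $t$, Theorem~\ref{thm:slice} applies to every subsequence of $\Gamma_k(t)$ along which $\cD_k(t)$ is bounded and the measures converge.

\emph{Step 2: convergence in time.} By \eqref{equi} and \eqref{energy}, $t\mapsto\int\psi\,dV_{\Gamma_k(t)}$ is uniformly H\"older continuous with exponent $1/2$ for smooth $\psi$. A subsequence therefore satisfies $V_{\Gamma_k(t)}\rightharpoonup V_t$ for all $t$, and the limit is weakly continuous. Put
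\[
y_k(t)=\big(\bu_kV_k(t),\ E_s(\bu_k)V_k(t),\ \cD_k(t)^{1/2}\big)\in\mathcal Z:=(\ell^2)^{12}\times\R .
\]
This sequence is bounded in $L^2(0,T;\mathcal Z)$. Its values with $\cD_k(t)\le L$ lie in a compact subset of $\mathcal Z$, and $\cD_k>L$ only on a set of times of measure at most $K/L$. So the sequence is tight.

By the fundamental theorem on Young measures \cite{Balder}, a subsequence converges weakly in $L^2(0,T;\mathcal Z)$ to some $y$ and generates probability measures $\pi_t$ on $\mathcal Z$. For almost every $t$, the measure $\pi_t$ is concentrated on the cluster points of $(y_k(t))_k$ and has barycenter $y(t)$. By a diagonal argument this holds for all $T$.

\emph{Step 3: identification of the limit.} Fix such a time $t$. Cluster points exist, so by Step~1 the measure $V_t$ is a generalized surface with at most $N$ exceptional points. Let $\mathcal C_t$ be the set of triples $(\bu V_t,\bE V_t,a)$ with the following properties: $a\ge0$ and $\int|\bu|^2+|\bE|^2\,dV_t\le a^2$; the matrix $\bE$ is symmetric with $\bE\bn=0$ and $\tr\bE=0$; and \eqref{W2}, \eqref{W3} hold with some $p$ that satisfies \eqref{pbound} for $V=V_t$.

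The equations are affine in $(\bu,\bE,p)$, so $\mathcal C_t$ is convex. It is closed in $\mathcal Z$ by weak compactness in $L^2(V_t)$. By Theorem~\ref{thm:slice} it contains all cluster points. Here it is essential that $C_V$ does not depend on the subsequence. Hence $\mathcal C_t$ contains the barycenter:
\[
y(t)=\big(\bu(t)V_t,\ \bE(t)V_t,\ a(t)\big)\in\mathcal C_t .
\]
The Radon--Nikodym derivatives with respect to $V_t\,dt$ are Borel versions of $\bu$ and $\bE$. This proves \eqref{W2} and \eqref{W3}.

The surfaces $\Gamma_k(t)$ satisfy \eqref{W1} up to the additional term $\int_0^t\!\int\psi\divG\bu_k$, which is $O(\eps_k^{1/2})$. Thus \eqref{W1} holds in the limit. By Theorem~\ref{thm:slice}, \eqref{energy} and weak lower semicontinuity,
\[
W(V_t)\le\limsup F_{\eps_k}(\Gamma_k(t))=W_0-\liminf\int_0^t\cD_k\,d\tau\le W_0-\int_0^ta(\tau)^2\,d\tau .
\]
This gives \eqref{W4}. We have constructed a weak solution with property~2.

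\emph{Step 4: structure at every time.} The mass is conserved by \eqref{W1} with $\psi=1$. We use the bubble tree theorem of Chen and Li \cite[Theorem~1]{CL}. It applies to smooth immersions of $M$ in a fixed ball with bounded $\int\kappa^2$ and with areas bounded above and away from zero. It provides a subsequence and a $W^{2,2}$ branched conformal immersion of a finite union $\Sigma$ of closed Riemann surfaces, of total genus at most that of $M$. The areas converge to the area of this immersion. After reparametrization, the immersions converge to it weakly in $W^{2,2}$ on compact subsets of $\Sigma$ minus a finite set. Since no area is lost, the measures $V_\Gamma$ converge to that of the limit, with its components suitably oriented. Applying this to smooth approximations of $\Gamma_k(t)$ proves property~1.

\emph{Step 5: long times.} By Fatou's lemma, $\int_0^\infty\liminf_k\cD_k\,dt\le W_0$. Choose $t_j\to\infty$ with $\liminf_k\cD_k(t_j)<1/j$. Let $\widetilde V_j$ be the translate of $V_{t_j}$ with barycenter zero. By Step~1, $\widetilde V_j$ is a weak limit of translated $\eps_k$-states of size at most $2j^{-1/2}$. Translates of states are states, and by \eqref{basic} we may assume that all of them lie in one ball. For each $j$ we select one, with $k\ge j$, whose surface measure is within $1/j$ of $\widetilde V_j$. Theorem~\ref{thm:slice} with $a=0$, applied to a convergent subsequence, gives property~3. \qed

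\begin{proof}[Proof of Corollary~\ref{cor:cont}]
A smooth solution conserves area and satisfies \eqref{W4} with equality. It is a weak solution on $[0,T_*)$, after averaging the fields over coinciding sheets. The proof of \eqref{equi} applies to it, and it stays in a bounded set. Hence $V_{\Gamma(t)}$ has a nonzero weak limit $V_*$ as $t\uparrow T_*$, and $W(\Gamma(t))$ decreases to some $W_*$. Apply Theorem~\ref{thm:main} with $\Gamma_0^k=\Gamma(t_k)$, $t_k\uparrow T_*$. This gives a weak solution with initial measure $V_*$ and initial energy $W_*$. Its concatenation with the smooth solution satisfies \eqref{W1}--\eqref{W4} on $[0,\infty)$.
\end{proof}

\end{document}
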